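# Homology of Hitchin surfaces in cocompact lattices

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** By a theorem of Kahn and Markovic [KM1], a cocompact lattice in $PSL_2(\mathbf C)$ contains the fundamental group of a closed hyperbolic surface. Liu and Markovic [LM], using the good pants homology of [KM2], showed that such surfaces account for the rational homology of the lattice. Every class of degree two has a multiple carried by a connected quasi-Fuchsian surface, and every rationally null-homologous family of closed geodesics has a finite cover which bounds one. For $PSL_2(\mathbf R)$ a statement of the second kind is due to Calegari [Ca].

Surface subgroups were found in many other lattices by Hamenstädt [Ha] and by Kahn, Labourie and Mozes [KLM]. The flip hypothesis of [KLM] excludes the principal $PSL_2(\mathbf R)$ of a split real group. In that setting Hitchin surface groups have been produced in particular arithmetic lattices, by explicit formulas or by bending [LRT], [Au]. These constructions do not prescribe a boundary or a homology class.

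In this paper we solve the two problems of [LM] for cocompact lattices in split real groups. We determine which families of curves bound a Hitchin surface and which subgroup of $H_2$ is generated by closed Hitchin surfaces. For simple groups not of symplectic type we determine exactly which classes are carried by a connected one. The results hold over $\mathbf Z$, without multiples or covers. They are proved in Section 1, and some consequences are given in Section 2.

The use of mixing to assemble surfaces comes from [KM1]. The identity 1.7(a) is a form of the square lemma of [KM2], and the element $z$ below corresponds to the extra rotation in the canonical lifts of [LM]. We replace the condition of being nearly geodesic by total positivity [Lu], [FG]. Gluing then requires no estimates, the boundaries of surfaces form a convex cone, and we can study this cone by duality.

**0.2.** Let $\mathbf G\ne1$ be a split adjoint semisimple group over $\mathbf R$ with Chevalley generators $e_i,f_i,h_i$. Let $G$ be the identity component of $\mathbf G(\mathbf R)$ and let $A=\exp(\sum\mathbf Rh_i)$. The centralizer of $A$ in $G$ is $MA$ with $M$ finite. Let $A^+\subset A$ be the set where all simple roots are $>1$.

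Write the sum of the positive coroots as $\sum n_ih_i$. Let $\phi:PGL_2\to\mathbf G$ be the principal homomorphism defined by $\sum\sqrt{n_i}\,e_i$ and $\sum\sqrt{n_i}\,f_i$. The involution $s=\phi\begin{pmatrix}0&1\\-1&0\end{pmatrix}$ represents the longest element $w_0$ of the Weyl group.

**0.3.** An *axis* is a pair $b=(yA,\gamma)\in G/A\times G$ with $y^{-1}\gamma y\in A^+$. We set $\lambda(b)=\lambda(\gamma)=y^{-1}\gamma y$. The *reverse* of $b$ is $\bar b=(ysA,\gamma^{-1})$. Each $\gamma$ conjugate into $A^+$ has $|M|$ axes; in $PSL_2(\mathbf R)$ it has one.

A *framed surface* is a compact connected oriented surface $S$ with $\chi(S)<0$, a homomorphism $\rho:\pi_1S\to G$, and an axis for the image of each oriented boundary loop. A hyperbolic metric with geodesic boundary defines a framed surface by means of $\phi$. A *Hitchin surface* is a framed surface which can be deformed continuously to one of these.

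When $S$ is closed this says that $\rho$ lies in the Hitchin component determined by $\phi$. Then $\rho$ is injective [La], [FG].

**0.4.** Let $\tilde G$ be the universal cover of $G$ and let $\pi=\pi_1G\subset\tilde G$. If $\gamma$ is conjugate into $A^+$, let $\tilde\gamma\in\tilde G$ be the exponential of its logarithm in a conjugate of $\mathrm{Lie}(A)$. It depends continuously on $\gamma$.

Let $z\in\pi$ be the class of the loop $\phi(PSO(2))$, suitably oriented. Take standard generators for the fundamental group of a Hitchin surface, with images $p_i,q_i,\gamma_j$. For any lifts $\dot p_i,\dot q_i\in\tilde G$ we have
$$\prod[\dot p_i,\dot q_i]\prod\tilde\gamma_j=z^{\chi(S)}.\tag{a}$$
For hyperbolic surfaces this is the classical Euler number formula, and the left side is constant under deformation.

**0.5.** We fix a torsion-free cocompact lattice $\Gamma\subset G$. Let $X=\Gamma\backslash G$, with Haar measure of mass $1$. Let $\tilde\Gamma=\pi_1X$ be the inverse image of $\Gamma$ in $\tilde G$. This central extension defines a homomorphism $o:H_2(\Gamma,\mathbf Z)\to\pi$. We set
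$$H=o^{-1}(\langle z^2\rangle).$$

A *curve* is a $\Gamma$-orbit $c$ of axes $(yA,\gamma)$ with $\gamma\in\Gamma$. Let $[c]\in H_1(X,\mathbf Z)$ be the class of $\tilde\gamma$. We also write $z$ for its class in $H_1(X,\mathbf Z)$. A Hitchin surface is *in* $\Gamma$ if $\rho$ takes values in $\Gamma$. Its boundary is then a list of curves.

**Theorem 0.6.** *(a) Curves $c_1,\dots,c_k$ $(k\ge1)$ form the boundary of a Hitchin surface in $\Gamma$ if and only if $\sum_i([c_i]+z)\in2\mathbf Zz$ in $H_1(X,\mathbf Z)$.*

*(b) The classes of closed Hitchin surfaces in $\Gamma$ generate $H$.*

*(c) If $\mathbf G$ is simple and not of type $C_n$ $(n\ge1)$, every element of $H$ is the class of a closed Hitchin surface in $\Gamma$.*

Recall that Hitchin surfaces are connected. In type $C_n$, which includes $A_1$ and $B_2$, the element $z$ has infinite order in $\pi$. By 0.4(a) the zero class is then not represented, so the exclusion in (c) is necessary. In that type we do not determine which individual classes occur.

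## 1. Proof of Theorem 0.6

**1.1.** We recall some results of [Lu]. Let $\mathcal B$ be the flag manifold, with standard opposite flags $B^+$ and $B^-=sB^+$. Let $U^\pm_{>0}$ be the totally positive unipotent semigroups, and set
$$G_{>0}=U^+_{>0}AU^-_{>0}=U^-_{>0}AU^+_{>0},\qquad \mathcal B_{>0}=U^+_{>0}B^-=U^-_{>0}B^+.$$
The set $G_{>0}$ is an open contractible subsemigroup of $G$, stable under multiplication on either side by $A$ and by $U^\pm_{>0}$. It contains the image under $\phi$ of every matrix in $SL_2(\mathbf R)$ with positive entries. Each $g\in G_{>0}$ is conjugate into $A^+$, and its attracting flag lies in $\mathcal B_{>0}$.

The antiautomorphism $\bar g=sg^{-1}s$ interchanges $U^+_{>0}$ and $U^-_{>0}$, and preserves $G_{>0}$. Let $\iota$ be the pinned automorphism defined by $-w_0$. It preserves $G_{>0}$, fixes the image of $\phi$, and satisfies $\lambda(\bar b)=\iota\lambda(b)$.

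We set
$$u=\phi\begin{pmatrix}1&0\\1&1\end{pmatrix}\in U^-_{>0},\qquad r=su,\qquad a_T=\phi\begin{pmatrix}e^T&0\\0&e^{-T}\end{pmatrix}.$$
Then $r^3=1$, $sr=u$ and $sr^{-1}=\bar u$. Since $a_Tua_T^{-1}\to1$ as $T\to\infty$, we have:

(a) *If $O$ is relatively compact in $G_{>0}$, then $t^{-1}Ot\subset G_{>0}u$ for $t=a_T$ with $T$ large.*

**1.2.** Since $G_{>0}$ is contractible, there is a unique continuous map $\kappa:G_{>0}\to G/A$ such that $(\kappa(g),g)$ is an axis and $\kappa$ is compatible with $\phi$. For $g,h\in G_{>0}$ and $n\ge1$ we have
$$\kappa(gh)=g\kappa(hg),\quad\kappa(g^n)=\kappa(g),\quad\kappa(\bar g)=s\kappa(g)s,\quad\kappa(\iota g)=\iota\kappa(g).\tag{a}$$
In each case the two sides differ by a continuous function with values in $M$, and they agree on elements coming from $PSL_2(\mathbf R)$.

For $x,y\in G$ let
$$\Gamma(x,y)=\{\gamma\in\Gamma;\ x^{-1}\gamma y\in G_{>0}\}.$$
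We have $\Gamma(x,y)\Gamma(y,y')\subset\Gamma(x,y')$. An element $\gamma\in\Gamma(x,x)$ has the axis $b(x,\gamma)=(x\kappa(x^{-1}\gamma x),\gamma)$, which is locally constant in $x$.

A *step* is a pair $d=(x,g)\in X\times G_{>0}$, regarded as going from $x$ to $xg$. Its reverse is $\bar d=(xgs,\bar g)$. A *loop* is a cyclic sequence of consecutive steps. If $x\in G$ lifts its starting point and $g$ is the product of its labels, the loop defines the curve of $b(x,xgx^{-1})$. By (a), this curve does not depend on the starting point, and reversing the loop reverses the curve.

**1.3.** A tuple of at least three flags is *positive* if it is a $G$-translate of
$$(B^+,B^-,u_1B^-,u_1u_2B^-,\dots),\qquad u_i\in U^+_{>0}.$$
We use the following results of [FG]. Positivity is preserved by cyclic permutations and by passing to subtuples. Each *side* (pair of cyclically consecutive flags) has a unique *frame* $xA$ such that the side is $(xB^-,xB^+)$ and the other flags lie in $xs\mathcal B_{>0}$.

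(a) *If two positive tuples have sides with frames $xA$ and $xsA$, their union along these sides is positive, and the other sides keep their frames. In particular, any flag of $x\mathcal B_{>0}$ may be inserted in a side with frame $xA$.*

(b) *Let $S$ be a framed surface with an auxiliary hyperbolic metric. Choose a nonempty finite union of disjoint simple closed geodesics containing $\partial S$. Suppose that there is a $\rho$-equivariant map from the endpoints of their lifts to $\mathcal B$, taking cyclically ordered tuples to positive tuples. Suppose also that the side determined by each boundary line has the frame prescribed by its axis. Then $S$ is a Hitchin surface.*

For (b) see [FG, §§6, 7 and Theorem 1.15], and [GLW] for the extension of positive maps from a dense subset of the circle. When $\partial S\neq\emptyset$, the logarithms of the boundary eigenvalues are linear in the logarithmic positive coordinates. The deformation therefore takes place in a convex set.

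**1.4.** A *piece* is a finite connected trivalent ribbon graph in which each half-edge $h$ has a mark $x_h\in X$ and a label $g_h\in G_{>0}$, subject to two rules.

(i) The half-edge following $h$ counterclockwise at its vertex has the mark $x_hr$.

(ii) If $h,h'$ form an edge, then $x_hg_h=x_{h'}s$ and $g_{h'}=\bar g_h$.

On the universal covering tree the marks lift to $G$, which defines a homomorphism from the fundamental group of the piece to $\Gamma$. Each boundary component of the thickened graph gives a loop with steps $(x_h,g_hu)$, hence a curve. We denote the sum of these curves by $\partial P$, where $P$ is the piece.

Two boundary components with curves $c,\bar c$ can be glued, using any element of $\Gamma$ which takes the axis of one to the reverse of the axis of the other. A finite collection of pieces with some such gluings is a *glued surface*, and the gluing circles are its *seams*. We show:

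(a) *Every component of a glued surface is a Hitchin surface in $\Gamma$.*

Consider first the tree of one piece. A vertex with lifted marks $x,xr,xr^2$ gives a positive triple whose sides have these frames. An edge with $xg=x's$ gives the positive quadruple $x(B^+,B^-,gB^-,gB^+)$, two of whose sides have the frames $xs$ and $x's$. By 1.3(a), a ball in the tree gives a positive tuple with one side of frame $x_h$ for each outgoing half-edge $h$.

Let $\gamma$ be the holonomy of a boundary line. If a half-edge on this line points forward and has the lifted mark $x$, then $x^{-1}\gamma x$ is a product of labels and copies of $u$. Hence the attracting flag of $\gamma$ lies in $x\mathcal B_{>0}$. For a half-edge pointing backward the same holds for the repelling flag, with $\bar u$ in place of $u$.

The ends of finitely many boundary lines leave a large ball through distinct half-edges. We insert their flags by 1.3(a) and delete all other flags. The resulting tuple is positive. The frame of the side belonging to a boundary line agrees with the frame of its axis. Indeed, both are defined for arbitrary labels, vary continuously, differ by an element of $M$, and agree for labels coming from $PSL_2(\mathbf R)$.

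At a seam the two frames are therefore $yA$ and $ysA$. Repeated use of 1.3(a) gives positivity for any finite set of lifts of seams and boundary components. Now 1.3(b) proves (a).

**1.5.** Let $\mu$ be a smooth $\iota$-invariant probability density with compact support in $G_{>0}$. Let $\mu_T$ be the density of $ga_Tg'$, where $g,g'$ are independent with density $\mu$. There is $\epsilon>0$ such that, uniformly in $x,y\in X$,
$$\sum_{g\in G;\ xg=y}\mu_T(g)=1+O(e^{-\epsilon T}).\tag{a}$$
Indeed, the left side is $\int_X\varphi_x(w)\varphi'_y(wa_T)\,dw$, where
$$\varphi_x(w)=\sum_{xg=w}\mu(g),\qquad\varphi'_y(w)=\sum_{wg=y}\mu(g).$$
These functions have integral $1$ and, since $X$ is compact, uniformly bounded derivatives of each order. Thus (a) is the exponential mixing of $a_T$ for smooth functions; see [KlM, §2.4], [KS]. (A reducible lattice is first replaced by a finite index product of irreducible lattices. Note that $a_T$ is unbounded in every simple factor.) In particular:

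(b) *There is a compact set $O_0\subset G_{>0}$ such that any two points of $X$ are joined by a step with label in $O_0$. All the sets $\Gamma(x,y)$ are nonempty.*

**1.6.** A loop with steps $(x_i,h_iu)$, $h_i\in G_{>0}$, determines a *crown*. This is a circular graph whose $i$-th vertex has half-edges marked $x_i,x_ir,x_ir^2$. The half-edge $x_i$ is joined to $x_{i+1}r^2$ with label $h_i$, and the half-edges $x_ir$ are left free.

By 1.5(b), any two free half-edges can be joined by an edge with label in $O_0$. However the free half-edges are joined, the given loop is a boundary component. We show:

(a) *There is a bounded set $O_1\subset G$ with the following property. For any curve $c$ and any integer $N\ge\|\log\lambda(c)\|$, the curve $c$ is defined by a crown with $N$ vertices and labels in $O_1$.*

Let $(yA,\gamma)$ represent $c$ and let $a=\lambda(c)^{1/N}$. The elements conjugate into $A^+$ form an open set on which $\lambda$ is smooth, and $\lambda(a'u^2)=a'$ for $a'\in A^+$. By the implicit function theorem there are $v\in U^+_{>0}$ and $a'\in A^+$, arbitrarily close to $1$ and $a$, with $\lambda(va'u^2)=a$. Then $h=va'u$ lies in $G_{>0}$ and in a fixed bounded set.

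Choose $x\in G$ with $x\kappa(hu)=yA$. Then $x^{-1}\gamma x=(hu)^N$, and $b(x,\gamma)=(yA,\gamma)$ by 1.2(a). This proves (a). It also shows that every axis of an element of $\Gamma$ has the form $b(x,\gamma)$.

Given two crowns with $N\ge2$ vertices each, we join the free half-edge at vertex $i$ of the first to the one at vertex $-i$ of the second. We call the resulting piece a *prism* and the new edges its *rungs*. Its boundary consists of the two given loops and $N$ quadrilaterals.

Only finitely many curves have $\lambda$ in a given bounded set. Applying (a) to two copies of $c$, we obtain:

(b) *There is a finite set $\mathcal C_0$ of curves such that, for any curve $c$ and any integer $N\ge\max(2,\|\log\lambda(c)\|)$, some piece has boundary $2c+c_1+\dots+c_N$ with all $c_i\in\mathcal C_0$.*

**1.7.** Let $E$ be a central extension of $\Gamma$ by a discrete abelian group $\Lambda$. Let $\sigma$ assign to each axis $(yA,\gamma)$, $\gamma\in\Gamma$, a lift of $\gamma$ to $E$, equivariantly for conjugation by $\Gamma$. We write $\sigma_x(\gamma)=\sigma(b(x,\gamma))$. Consider the condition:

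(a) *For $x,y\in G$ and $\alpha,\alpha'\in\Gamma(x,y)$, the element $\sigma_x(\alpha\beta)\sigma_x(\alpha'\beta)^{-1}$ is independent of $\beta\in\Gamma(y,x)$.*

We show:

(b) *If (a) holds, there are a homomorphism $\theta:\tilde\Gamma\to E$ over $\Gamma$ and an element $\zeta\in\Lambda$ such that $\sigma(yA,\gamma)=\zeta\theta(\tilde\gamma)$ for every such axis.*

For $y\in G$, let $\mathcal T_y$ be the set of maps $\tau:\Gamma(1,y)\to E$ which lift the inclusion and satisfy
$$\tau(\alpha)\tau(\alpha')^{-1}=\sigma_1(\alpha\beta)\sigma_1(\alpha'\beta)^{-1}\qquad(\beta\in\Gamma(y,1)).$$
By (a) this is a principal homogeneous space for $\Lambda$. Evaluation at $\alpha$ trivializes $\mathcal T=\bigsqcup_y\mathcal T_y$ over $\alpha^{-1}G_{>0}$. The transition functions are locally constant, since the same $\beta$ serves for all nearby $y$. Thus $\mathcal T$ is a covering of $G$.

The group $E$ acts on $\mathcal T$: an element $e$ over $\gamma$ sends $\tau\in\mathcal T_y$ to the element $\alpha\mapsto\tau(\alpha\gamma)e^{-1}$ of $\mathcal T_{\gamma y}$. Choose a continuous lift $\Psi:\tilde G\to\mathcal T$ of $\tilde G\to G$. It is equivariant for a unique homomorphism $\theta:\tilde\Gamma\to E$ over $\Gamma$.

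Fix $x\in G$, a lift $\dot x\in\tilde G$, and elements $\alpha\in\Gamma(1,x)$, $\beta\in\Gamma(x,1)$. Let $\tau=\Psi(\dot x)$. For $\gamma\in\Gamma(x,x)$, choose a path $g_t$ from $1$ to $x^{-1}\gamma x$ which starts along a one-parameter subgroup and lies in $G_{>0}$ for $t>0$. By continuity of $g\mapsto\tilde g$, the path $xg_t$ lifts to a path from $\dot x$ to $\tilde\gamma\dot x$. It stays in $\alpha^{-1}G_{>0}$, so that
$$\tau(\alpha\gamma)=\tau(\alpha)\theta(\tilde\gamma).$$
By 1.2(a) we have $b(1,\alpha\gamma\beta)=\alpha\, b(x,\gamma\beta\alpha)$. Hence for $\gamma,\gamma'\in\Gamma(x,x)$,
$$\theta(\tilde\gamma)\theta(\tilde\gamma')^{-1}=\sigma_x(\gamma\beta\alpha)\sigma_x(\gamma'\beta\alpha)^{-1}.$$

Take $y=xg^{-1}$ with $g\in G_{>0}$ close to $1$. Then $\gamma,\gamma'\in\Gamma(x,y)$ and $1,\beta\alpha\in\Gamma(y,x)$. By (a), the last expression equals $\sigma_x(\gamma)\sigma_x(\gamma')^{-1}$. Therefore $\sigma_x(\gamma)\theta(\tilde\gamma)^{-1}\in\Lambda$ is independent of $\gamma$. It is locally constant in $x$, hence constant. Since every axis has the form $b(x,\gamma)$, this proves (b).

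**1.8.** A *pair of pants* is a piece of genus $0$ with three boundary components, together with standard generators of its fundamental group. It has three boundary axes $b_1,b_2,b_3$, whose elements have product $1$. In the setting of 1.7 we show:

(a) *Suppose that $\sigma(\bar b)=\sigma(b)^{-1}$ for all $b$, and that $\sigma(b_1)\sigma(b_2)\sigma(b_3)=1$ for every pair of pants. Then 1.7(a) holds, and in 1.7(b) we have $\zeta^2=1$ and $\theta(z)=\zeta$.*

Let $\alpha_1,\alpha_2\in\Gamma(x,y)$ and $\beta_1,\beta_2\in\Gamma(y,x)$. Replacing $x,y$ by $xt,yt$ with $t\in A$ changes neither these sets nor the axes. By 1.1(a) we may thus assume that all $x^{-1}\alpha_iy$ and $y^{-1}\beta_jx$ lie in $G_{>0}u$.

For each $i,j$ we get a crown with two vertices. We join its free half-edges using a fixed $\delta\in\Gamma(xr,yrs)$. The result is a pair of pants with boundary elements
$$\alpha_i\beta_j,\qquad(\delta\beta_j)^{-1},\qquad(\alpha_i\delta^{-1})^{-1}.$$
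The second axis depends only on $j$ and the third only on $i$. Hence $\sigma_x(\alpha_i\beta_j)=p_iq_j$ for suitable $p_i,q_j\in E$, which gives 1.7(a). The first hypothesis now gives $\zeta^2=1$. The second, with 0.4(a), gives $\theta(z)=\zeta^3=\zeta$.

**1.9.** Let $V$ be the real vector space generated by the curves, with relations $\bar c=-c$. Let $C\subset V$ be the convex cone generated by the boundaries of pieces. In 1.9–1.11 we fix a linear form $f:V\to\mathbf R$ which is $\ge0$ on $C$. We write $f(\ell)$ for its value on the curve of a loop $\ell$.

Applying 1.6(b) to $c$ and to $\bar c$, we find a constant $K$ with
$$|f(c)|\le K(1+\|\log\lambda(c)\|).\tag{a}$$
We show that for any $\iota$-invariant continuous function $\eta$ with compact support in $G_{>0}$,
$$\int_X\sum_{\gamma\in\Gamma(x,x)}\eta(x^{-1}\gamma x)\,f(b(x,\gamma))\,dx=0.\tag{b}$$

For a curve $c$ represented by $(yA,\gamma)$, let $v(c)$ be the covolume of $y^{-1}\Gamma y\cap A$ in $A$. It is finite, since $\Gamma$ meets the centralizer of $\gamma$ in a cocompact subgroup. We have $v(\bar c)=v(c)$. Grouping the terms of (b) by curves and unfolding, we obtain the finite sum $\sum_cf(c)v(c)W(\lambda(c))$, where
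$$W(a)=\int\eta(kak^{-1})\,dk.$$
The integral is taken over those $kA\in G/A$ for which $kak^{-1}\in G_{>0}$ and $\kappa(kak^{-1})=kA$. By 1.2(a) we have $W(\iota a)=W(a)$. Thus the terms of $c$ and $\bar c$ cancel, and (b) follows.

**1.10.** Let $O\supset O_0$ be an open relatively compact subset of $G_{>0}$, stable under $\iota$ and under $g\mapsto\bar g$. We give $X\times O$ the normalized Haar measure, which is preserved by reversal of steps. Fix $t$ as in 1.1(a). We associate with a step $(x,g)\in X\times O$ the step $(xt,hu)$, where $h=t^{-1}gtu^{-1}$. In this way every loop with labels in $O$ gives a crown with the same curve.

A *double step* is a pair $(d,d')$ with $d=(x,g)$ and $d'=(x',g')$ in $X\times O$. We regard it as going from $(x,x'g')$ to $(xg,x')$ in $X\times X$. A closed path of $N\ge2$ double steps amounts to two loops $\ell,\ell'$, traversed in opposite orders. Their crowns can be completed to a prism.

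We choose the rungs independently, each possible label $w$ having probability proportional to $\mu_T(w)$. Let $Q_T(d,d')$ be the expected value of $f$ on the quadrilateral belonging to $(d,d')$. It is a continuous function of the double step alone, and $Q_T=O(T)$ by 1.9(a). Since $f\ge0$ on $C$, the prisms for $\ell,\ell'$ and for their reverses give
$$f(\ell)+f(\ell')+\sum Q_T(d,d')\ge0,\qquad -f(\ell)-f(\ell')+\sum Q_T(\bar d,\bar d')\ge0.\tag{a}$$

We show:
$$\lim_{T\to\infty}\iint Q_T(d,d')=0.\tag{b}$$
By 1.5(a), omitting the normalizing factors for the two rungs changes the integral by $O(Te^{-\epsilon T})$. The holonomy of the quadrilateral is
$$\bar hu\cdot wu\cdot\bar h'u\cdot\bar w'u,$$
where $h,h'$ come from $d,d'$ and $w,w'$ are the labels of the rungs. The integral over $x'$ and the sum over $w$ combine into an integral over $w\in G$. What remains is the left side of 1.9(b). Here $\eta$ is the density of the displayed product, when $g,g'$ are uniform in $O$, the labels $w,w'$ have density $\mu_T$, and all four are independent. This density is $\iota$-invariant, so (b) follows.

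**1.11.** We show:

(a) *The form $f$ vanishes on $C$.*

Let $D_T(d,d')=Q_T(d,d')+Q_T(\bar d,\bar d')$. By 1.10(a), its sum over any closed path is $\ge0$; a path of length one is traversed twice. We apply the usual shortest path construction. For $p\in X\times X$, let $\psi_T(p)$ be the infimum of $\sum D_T$ over all paths ending at $p$, including the empty path.

Any path can be closed by one double step, so $\psi_T$ is bounded. It is an infimum of continuous functions indexed by sequences of labels, so it is measurable. The function
$$D'_T=D_T+\psi_T(\text{start})-\psi_T(\text{end})$$
is $\ge0$. It has the same integral as $D_T$ and the same sums over closed paths. By 1.10(b), $D'_T\to0$ almost everywhere along some sequence $T\to\infty$. Call a double step *good* if this convergence holds at it.

The two left sides in 1.10(a) are nonnegative and add up to $\sum D'_T$. Hence, for a closed path of good double steps, along the same sequence,
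$$f(\ell)+f(\ell')=-\lim\sum Q_T(d,d').\tag{b}$$

Now let $\alpha_1,\alpha_2\in\Gamma(x,y)$ and $\beta_1,\beta_2\in\Gamma(y,x)$. Let $\ell_{ij}$ be the loop with the two steps $(\Gamma x,x^{-1}\alpha_iy)$ and $(\Gamma y,y^{-1}\beta_jx)$. We choose $O$ to contain these labels. Define $\ell'$ like $\ell_{11}$, using points $x',y'$ close to $x,y$.

The four pairs $(\ell_{ij},\ell')$ involve four double steps. Each of them depends on $(x,y,x',y')\in G^4$ by a local diffeomorphism. After a small perturbation, which does not change the curves, all four are good. In the alternating sum of the equations (b) the right sides cancel, and we get
$$f(\ell_{11})-f(\ell_{21})=f(\ell_{12})-f(\ell_{22}).$$
This is 1.7(a) for $E=\Gamma\times\mathbf R$ and $\sigma(b)=(\gamma,f(b))$. Therefore $f(c)=\theta([c])+\zeta$ with $\theta\in H^1(X,\mathbf R)$. Since $f(\bar c)=-f(c)$, we have $\zeta=0$. By 0.4(a), $f(\partial P)=\chi(P)\theta(z)$ for every piece $P$.

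It remains to check that $\theta(z)=0$. Represent $\theta$ by a closed $1$-form. For $Y,Y'\in\mathfrak g$ we have
$$\int_X\theta([Y,Y'])=\int_X\big(Y\theta(Y')-Y'\theta(Y)\big)=0.$$
Since $\mathfrak g=[\mathfrak g,\mathfrak g]$, it follows that $\int_X\theta(Y)=0$ for all $Y\in\mathfrak g$. Every orbit of $\phi(PSO(2))$ represents $z$, so averaging over these orbits gives $\theta(z)=0$. This proves (a). The last argument also shows that $z$ has finite order in $H_1(X,\mathbf Z)$.

**1.12.** We show:

(a) *Every piece $P$ occurs in a closed glued surface.*

Let $V_0\subset V$ be spanned by $\mathcal C_0$ and the boundary curves of $P$. It is finite dimensional, and $V=V_0+C$ by 1.6(b).

Suppose that $-\partial P\notin C$. Then the convex cone $C\cap V_0$ is not a linear subspace. Hence some linear form on $V_0$ is $\ge0$ on this cone without vanishing on it. Since $V=V_0+C$, the extension theorem of M. Riesz extends it to a form on $V$ which is $\ge0$ on $C$. This contradicts 1.11(a).

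Thus $\partial P+\sum t_i\partial P_i=0$ for some pieces $P_i$ and numbers $t_i\ge0$. The equations have integer coefficients, so the $t_i$ can be taken rational. Clearing denominators and doubling, we get a collection of pieces which contains $P$. In it each $c$ occurs as often as $\bar c$, and an even number of times if $c=\bar c$. All boundary components can then be glued in pairs.

**1.13.** If two seams carry the same curve, we may make the map to $B\Gamma$ and the axes agree along them, cut both, and reglue crosswise. This *exchange* produces a glued surface with the same boundary and, in the closed case, the same homology class. A seam can likewise be exchanged with a boundary component carrying the same curve. We show:

(a) *For any curves $c_1,\dots,c_k$ there is a connected closed glued surface $S_0$ with distinct seams carrying $c_1,\dots,c_k$, whose union has connected complement.*

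Take two crowns for each $c_i$, all with the same large even number of vertices. Join their free half-edges so as to obtain a single piece. Do the same for the $\bar c_i$, and glue the two pieces along these $2k$ curves. By 1.12(a) we can add pieces and glue all remaining boundary components. Let $S_0$ be the component containing the first two pieces. Cutting it along one of the two seams for each $i$ leaves it connected. This proves (a).

Exchanging along these seams, we obtain:

(b) *If $S_i$ is a connected glued surface with a seam or boundary component carrying $c_i$, then $S_0\sqcup S_1\sqcup\dots\sqcup S_k$ can be made connected by exchanges. Any of $S_1,\dots,S_k$ may be omitted.*

**1.14.** We prove 0.6(a). The condition is necessary by 0.4(a), since $\chi(S)\equiv k\pmod2$.

Assume that it holds. Let $L$ be the abelian group generated by the curves with relations $\bar c=-c$. Let $L'\subset L$ be generated by the boundaries of pieces. By 1.8(a), any homomorphism $L/L'\to\mathbf R/\mathbf Z$ has the form $c\mapsto\theta([c]+z)$, where $\theta$ is a character of $H_1(X,\mathbf Z)$ with $\theta(2z)=0$. It therefore vanishes on $\sum c_i$. Hence $\sum c_i\in L'$.

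By 1.12(a), the negative of the boundary of a piece is equal in $L$ to a sum of boundaries of pieces. So there is a collection of pieces whose total boundary is $\sum c_i$ in $L$. After adding the pieces of the surface in 1.13(a), we can select distinct boundary components carrying $c_1,\dots,c_k$. The remaining ones have sum $0$ in $L$ and can be glued in pairs. We make the result connected by 1.13(b), and apply 1.4(a).

**1.15.** We prove 0.6(b). By 0.4(a), the class of a closed Hitchin surface in $\Gamma$ lies in $H$. Let $H'$ be the subgroup generated by the classes of closed glued surfaces. It suffices to show that any character $\omega:H_2(\Gamma,\mathbf Z)\to\Lambda=\mathbf R/\mathbf Z$ which is trivial on $H'$ is trivial on $H$.

Let $E$ be the central extension corresponding to $\omega$. We seek $\sigma$ as in 1.8(a). Choose lifts $\hat\gamma\in E$ compatible with inversion, and write $\sigma(b)=\hat\gamma\,\xi(b)$, where $\xi(b)\in\Lambda$ and $\xi(\bar b)=\xi(b)^{-1}$.

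The required conditions are linear equations for $\xi$. There is one for each pair of pants. There is also one for each axis $b$ and each $\delta\in\Gamma$, expressing equivariance, which we attach to an annulus from $b$ to $\delta b$. Since $\Lambda$ is divisible, the system is solvable provided that every integer relation among the left sides also holds among the right sides.

Such a relation is a finite signed family of pants and annuli whose boundary axes cancel. Reverse the orientation of the negative members and glue. This gives a closed oriented surface $F$ mapping to $B\Gamma$, and the corresponding combination of right sides is $\omega([F])^{\pm1}$. We claim that $[F]\in H'$.

Each negative pair of pants $P$ occurs in a closed glued surface $S_P$. Adding $[S_P]$ amounts to replacing the reversed $P$ by $S_P\setminus P$. A reversed annulus is again an annulus of the same kind, and annuli between pieces only change the element of $\Gamma$ used in a gluing. We are left with closed glued surfaces and with tori made of annuli.

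Such a torus contains a curve $c$. By 1.13(a) there is a closed glued surface with a seam carrying $c$, and an exchange inserts the torus into this seam. The result is again a closed glued surface, so the class of the torus lies in $H'$. This proves the claim.

Hence $\sigma$ exists. By 1.8(a) there is a homomorphism $\theta:\tilde\Gamma\to E$ over $\Gamma$ with $\theta(z^2)=1$. It follows that $\omega=\theta|_\pi\circ o$, so $\omega$ is trivial on $H$. Thus $H'=H$.

**1.16.** We prove 0.6(c). We first represent the negative of the class of a closed glued surface $S$.

Assume that the rank is $\ge3$. In degrees below the real rank, the real cohomology of $\Gamma$ is given by the invariant forms on the symmetric space [BW, Chapters V, VII]. Since $G$ is not Hermitian, $H_2(\Gamma,\mathbf Z)$ is finite. If $m\ge2$ annihilates it, then $-[S]=(m-1)[S]$.

In the remaining types $A_2,G_2$, the group $\mathbf G(\mathbf R)$ is connected, so $j=\phi\begin{pmatrix}0&1\\1&0\end{pmatrix}$ lies in $G$. It normalizes $G_{>0}$, commutes with $s$, and inverts $r$. In each piece we replace the marks $x$ by $xj$ and the labels $g$ by $jgj$, and we reverse the cyclic orders. We obtain a piece with the same holonomy and the opposite orientation.

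By the connectedness argument of 1.2, a boundary axis $(yA,\gamma)$ becomes $(yjA,\gamma^{-1})$. This operation $c\mapsto c^*$ commutes with reversal. We therefore get a closed glued surface $S^*$ with $[S^*]=-[S]$.

In both cases 1.15 shows that any $\alpha\in H$ is the class of a nonempty closed glued surface $S$. Choose a seam in each component of $S$, and a further curve $c$. Let $S_0$ be given by 1.13(a) for the curves of these seams, together with $m-1$ copies of $c$ in the first case, or with $c,c^*$ in the second. Apply 1.13(b) to $S_0$, the components of $S$, and either $m-1$ further copies of $S_0$ or the surface $S_0^*$. The result is connected and has class $\alpha$. The theorem is proved.

## 2. Applications

**2.1.** Let $\gamma\in\Gamma$ be conjugate in $G$ to an element of $A^+$. By 1.13(a), $\gamma$ is the image of a nonseparating simple closed curve on a closed Hitchin surface in $\Gamma$. It is not necessary to replace $\gamma$ by a power.

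If $\mathbf G$ is simple of rank $\ge2$, then $H_1(X,\mathbf Z)$ is finite. Indeed, $\Gamma$ has finite abelianization by Kazhdan's theorem, $\langle z\rangle$ has finite index in $\pi$, and $z$ has finite order in $H_1(X,\mathbf Z)$. Hence there is $k\geq1$, depending only on $\Gamma$, such that $k$ copies of any curve bound a Hitchin surface in $\Gamma$.

**2.2.** For any $\mathbf G$ as in 0.2, *the space $H_2(\Gamma,\mathbf Q)$ is spanned by the classes of closed surface subgroups of $\Gamma$.*

To see this, conjugate $\phi$ by elements of $\mathbf G(\mathbf R)$. This changes the sign of $z\in\pi\otimes\mathbf Q$ independently in each symplectic factor, and the resulting elements span $\pi\otimes\mathbf Q$. Each of them lies in the image of $o\otimes\mathbf Q$, by 0.4(a) and 2.1. The corresponding subgroups $H$ therefore span $H_2(\Gamma,\mathbf Q)$, and we apply 0.6(b) to each.

**2.3.** Let $G=SL_n(\mathbf R)$ with $n\ge3$ odd. Then $\pi=\mathbf Z/2$, and $o$ is the second Stiefel–Whitney class $w_2$ of the standard flat bundle. By 0.6(b) and (c), a class $\alpha\in H_2(\Gamma,\mathbf Z)$ is the fundamental class of a Hitchin surface subgroup of $\Gamma$ if and only if $w_2(\alpha)=0$. In particular, $2\alpha$ is always such a class.
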